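\documentclass{amsart}
\usepackage{amssymb,amsmath,esint,hyperref}

\newcommand{\ddbar}{\sqrt{-1}\partial\bar\partial}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\m}{\mathfrak{m}}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\title[Singular K\"ahler metrics and their singular sets]
{Singular K\"ahler metrics, RCD spaces, and the dimension of the singular set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider generically smooth K\"ahler metrics of full Monge-Amp\`ere mass
on compact normal K\"ahler spaces, with Ricci current bounded below. We prove
that the metric completion is always a non-collapsed RCD space. Where the
potential is locally bounded, the completion is homeomorphic to the
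underlying space, and the Hausdorff dimension of every analytic subset is
twice its complex dimension. This determines the dimension of the singular
set of a singular K\"ahler-Einstein metric, and gives the codimension four
bound without an upper bound for the Ricci curvature.
\end{abstract}

\maketitle

\section{Introduction}

Pluripotential theory produces K\"ahler-Einstein metrics on many singular
varieties, see \cite{EGZ,BBEGZ,BG}. These metrics are smooth on a Zariski
open set, but their construction says little about distances near the
singularities. Following the diameter and Sobolev estimates of
Guo-Phong-Song-Sturm~\cite{GPSS}, Sz\'ekelyhidi~\cite{Sz} proposed the
following picture.

\begin{conj}\label{conj}
Let $X$ be a compact normal K\"ahler space of dimension $n$, and let $\omega$
be a positive current with bounded potentials in a K\"ahler class. Suppose
that on $X^{reg}$ it is a K\"ahler metric with $\Ric(\omega)=\lambda\omega$.
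Then the completion of $(X^{reg},\omega)$ is a non-collapsed
$RCD(\lambda,2n)$ space, and it is homeomorphic to $X$.
\end{conj}

The main theorem of \cite{Sz} proves this when $\omega$ is polarized and can
be approximated by constant scalar curvature metrics on a resolution. It also
shows that the metric singular set $\mathcal S$, consisting of the points
with a non-Euclidean tangent cone, equals $X^{sing}$ and has
$\dim_{\mathcal H}\mathcal S\leq 2n-4$.

After further work in \cite{GS,CCHSTT,FGS,Sz2,dBS}, the conjecture was proved
for all klt spaces by Guo-Song-Sturm~\cite[Theorem 1.1, Corollary 1.1]{GSS}.
They treat metrics with bounded potentials and $L^p$ volume density that are
smooth on $X^{reg}$ and have Ricci curvature bounded below. They obtain
$\mathcal S=X^{sing}$ and $\dim_{\mathcal H}\mathcal S\leq 2n-3$, which they
improve to $2n-4$ if the Ricci curvature is also bounded above. Very recently
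Fu-Song~\cite[Theorem 1.1]{FS} showed that for twisted K\"ahler-Einstein
metrics on projective log canonical pairs, the completion is an RCD space
homeomorphic to the klt locus.

In this paper we replace these upper bounds for the dimension by an exact
formula, valid for every analytic subset. We also prove the RCD property
without assuming that $X$ is projective or $\mathbb Q$-Gorenstein, that the
potential is bounded, or that the volume density is in $L^p$. Throughout, $X$
is a connected compact normal K\"ahler space of dimension $n\geq2$, and
$\theta$ is a smooth K\"ahler metric on $X$, in the sense of local
embeddings.

\begin{definition}\label{defn}
Let $\varphi\leq0$ be $\theta$-plurisubharmonic and $\lambda\in\mathbb R$.
The current $\omega=\theta+\ddbar\varphi$ is \emph{$\lambda$-admissible} if
there is a proper analytic subset $Z\supset X^{sing}$, with complement $M$,
such that:
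\begin{enumerate}
\item[(a)] $\omega$ is a smooth K\"ahler metric on $M$, and
$\int_M\omega^n=\int_X\theta^n$.
\item[(b)] $\Ric(\omega)\geq\lambda\omega$ as currents on $X^{reg}$. That is,
if $\omega=\ddbar\phi$ in a chart of $X^{reg}$, then
$-\log\det(\phi_{i\bar j})-\lambda\phi$ extends across $Z$ as a
plurisubharmonic (psh) function.
\end{enumerate}
We write $(\hat X,d)$ for the metric completion of $(M,\omega)$, and $\m$ for
the measure $\omega^n/n!$, extended by zero.
\end{definition}

The volume condition in (a) is automatic if $\varphi$ is bounded. Our main
result is the following.

\begin{thm}\label{thm:main}
Let $\omega$ be $\lambda$-admissible, and let $N\subset X$ be the set of
points near which $\varphi$ is unbounded.
\begin{enumerate}
\item $(\hat X,d,\m)$ is a non-collapsed $RCD(\lambda,2n)$ space.
\item The set $N$ is analytic, and the identity of $M$ extends to a
homeomorphism from $X\setminus N$ onto an open subset of $\hat X$. This
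subset is all of $\hat X$ if $\varphi=-\infty$ on $N$, and in particular if
$\varphi$ is bounded.
\item Every nonempty locally closed analytic subset $V\subset X\setminus N$
satisfies
\[ \dim_{\mathcal H}(V,d)=2\dim_{\mathbb C}V. \]
\end{enumerate}
\end{thm}

We do not know of an earlier proof of (3), even for smoothable
K\"ahler-Einstein varieties. It has the following consequence, where we set
$\dim\emptyset=-\infty$.

\begin{cor}\label{cor:bounded}
Suppose that $\varphi$ is bounded, and that on $X^{reg}$ the current $\omega$
is a K\"ahler metric with $\Ric(\omega)\geq\lambda\omega$. Then $\hat X$ is a
non-collapsed $RCD(\lambda,2n)$ space homeomorphic to $X$, and
\begin{equation}\label{eq:dimS}
\dim_{\mathcal H}\mathcal S\leq 2\dim_{\mathbb C}X^{sing}\leq 2n-4.
\end{equation}
If also $\Ric(\omega)\leq C\omega$ on $X^{reg}$, for instance if $\omega$ is
K\"ahler-Einstein, then $\mathcal S=X^{sing}$ and
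$\dim_{\mathcal H}\mathcal S=2\dim_{\mathbb C}X^{sing}$.
\end{cor}

This contains the main theorem of \cite{Sz}, and improves both dimension
bounds of \cite{GSS}. Since $\mathcal S=X^{sing}$ in the setting of
\cite[Corollary 1.1]{GSS}, the first inequality in \eqref{eq:dimS} is an
equality there too.

Unbounded potentials arise on log canonical pairs $(X,D)$, with $D$ an
effective $\mathbb R$-divisor. Recall that an adapted measure $\Omega$ of
such a pair is given on a log resolution by a smooth volume form times
$\prod|s_i|^{2a_i}$, where the $a_i\geq-1$ are the discrepancies. The next
result applies to the metrics of \cite{BBEGZ,BG}. It removes the projectivity
assumption from \cite[Theorem 1.1]{FS}, and determines the singular set and
its dimension.

\begin{cor}\label{cor:lc}
Let $(X,D)$ be log canonical, and let $Z=X^{sing}\cup\mathrm{Supp}\,D$.
Suppose that $\omega$ satisfies Definition~\ref{defn}(a), and that on $M$ we
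have $\omega^n=e^{-\lambda\varphi}\Omega$ and
$\Ric(\omega)=\lambda\omega+\xi$, with $\Omega$ adapted and $\xi\geq0$ a
smooth form on $X$. Then $\hat X$ is a non-collapsed $RCD(\lambda,2n)$ space
homeomorphic to the klt locus $X^{klt}$ of the pair. Moreover
$\mathcal S=Z\cap X^{klt}$, and
$\dim_{\mathcal H}\mathcal S=2\dim_{\mathbb C}(Z\cap X^{klt})$.
\end{cor}

We leave open whether the condition $\varphi|_N=-\infty$ in (2) holds for all
admissible currents, and whether $\mathcal H^{2\dim V}$ is locally finite on
$V$. We also do not address the H\"older estimates, or the currents that are
not generically smooth, considered in \cite{GSS}.

The proof starts from the following approximation result. For a K\"ahler
metric $\omega_j$, let $\rho_j$ be the smallest nonnegative function with
$\Ric(\omega_j)\geq(\lambda-\rho_j)\omega_j$.

\begin{thm}\label{thm:approx}
Let $\omega$ be $\lambda$-admissible. There is a resolution $\pi:Y\to X$
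which is an isomorphism over $M$, a K\"ahler metric $\eta$ on $Y$, and
K\"ahler metrics $\omega_j=\pi^*\theta+j^{-1}\eta+\ddbar\varphi_j$ on $Y$,
such that
\[ \varphi_j\to\varphi\ \text{ in } C^\infty_{loc}(M),
\qquad \int_Y\rho_j\,\omega_j^n\to0. \]
\end{thm}

In Section~\ref{sec:RCD} we show that this $L^1$ control implies the RCD
property. Earlier criteria require an $L^2$ or $L^p$ bound
\cite{Sz,GS,CCHSTT}. Guo-Song-Sturm~\cite{GSS} observed that the K\"ahler
condition allows one to go down to $L\log L$, by estimating logarithmic
gradients of eigenfunctions. We exploit the K\"ahler condition through a
truncated Bochner identity, in which the Ricci curvature is paired with a
bounded tensor. This needs no Sobolev or heat kernel estimates for the
$\omega_j$, which is why unbounded potentials are allowed.

In Section~\ref{sec:homeo} we prove (2) and (3). The papers
\cite{Sz,Sz2,GSS,FS} separate points by grafting sections from tangent cones,
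following Donaldson-Sun~\cite{DS}. Instead we compare two estimates for local
Bergman kernels with weight $e^{-k\phi}$. Off the diagonal the kernel decays
like $e^{-c\sqrt k\,d}$. On the diagonal it is bounded below by a power of
$k$, even at singular points, by Ohsawa-Takegoshi extension from an
exceptional divisor. So points at mutual distance $k^{-1/2}(\log k)^2$ give
almost orthogonal kernel functions, and counting Taylor coefficients shows
that an $m$-dimensional submanifold has room for only $O(k^m)$ such points.

In Section~\ref{sec:approx} we prove Theorem~\ref{thm:approx}, independently
of Sections~\ref{sec:RCD} and \ref{sec:homeo}. In Section~\ref{sec:KE} we
localize an argument from \cite{Sz} to identify the metric singular set, and
we deduce the corollaries.

\section{Background}\label{sec:background}

We use the Riemannian Laplacian $\Delta=2\tr_\omega\ddbar$. The constants
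$c,C>0$ may change from line to line.

\subsection{Non-collapsed RCD spaces}
Let $M$ be a connected Riemannian manifold of dimension $2n$ with finite
volume measure $\m$, and completion $\hat X$. Assume that there are
$\zeta_i\in C_c^\infty(M)$ with
\begin{equation}\label{eq:cutoff}
0\leq\zeta_i\leq1,\qquad \zeta_i\to1\text{ locally uniformly},\qquad
\int_M|\nabla\zeta_i|^2\,d\m\to0.
\end{equation}
Truncating and multiplying by $\zeta_i$ shows that $C_c^\infty(M)$ is dense
in $W^{1,2}(M)$. Hence $\Delta$ is self-adjoint on
$D(\Delta)=\{u\in W^{1,2}(M):\Delta u\in L^2\}$. We need the following
variant of Honda's criterion~\cite{Honda}, in which $\hat X$ need not be
compact. See also Honda-Sun~\cite{HS}.

\begin{prop}\label{prop:criterion}
Suppose that $\Ric\geq\lambda$ on $M$, and that $\nabla^2u\in L^2(M)$ for all
$u\in D(\Delta)$. Then $(\hat X,d,\m)$ is a non-collapsed $RCD(\lambda,2n)$
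space.
\end{prop}

\begin{proof}
Functions in $C_c^\infty(M)$ are Lipschitz on $\hat X$, and bounded Lipschitz
functions lie in $W^{1,2}(M)$. So the Cheeger energy of $\hat X$ is the
Dirichlet energy, with domain $W^{1,2}(M)$, and it is quadratic. A Sobolev
function with $|\nabla u|\leq1$ has a $1$-Lipschitz representative, because
$d$ is the length metric of $M$. By \cite{AGS,EKS,CM}, the RCD property is
then equivalent to the inequality
\begin{equation}\label{eq:BE}
\frac12\int|\nabla u|^2\Delta h\,d\m\geq\int h\Big(\frac{(\Delta u)^2}{2n}
+\langle\nabla u,\nabla\Delta u\rangle+\lambda|\nabla u|^2\Big)d\m
\end{equation}
for all $u,h\in D(\Delta)$ with $\Delta u\in W^{1,2}$, $h\geq0$ and
$h,\Delta h\in L^\infty$.

Approximating $u$ by its heat flow, we can assume that it is smooth on $M$.
Let $q=|\nabla u|^2$ and $q_\delta=q/(1+\delta q)$. Then
$|\nabla q_\delta|\leq C_\delta|\nabla^2u|$, so $q_\delta\in W^{1,2}(M)$.
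Bochner's formula gives
\[ \frac12\Delta q_\delta\geq R_\delta:=
\frac{|\nabla^2u|^2+\langle\nabla u,\nabla\Delta u\rangle+\lambda q}
{(1+\delta q)^2}-\frac{4\delta q\,|\nabla^2u|^2}{(1+\delta q)^3}, \]
and $|R_\delta|$ is bounded by an integrable function independent of
$\delta$. Testing with $\zeta_ih$ and letting $i\to\infty$, we get
\[ \frac12\int q_\delta\,\Delta h=-\frac12\int\langle\nabla q_\delta,
\nabla h\rangle\geq\int hR_\delta. \]
Letting $\delta\to0$ proves \eqref{eq:BE}.

By the Bishop-Gromov inequality, $\m(B(p,r))\geq cr^{2n}$ for $r\leq1$,
locally uniformly in $p$. So the $\m$-null set $\hat X\setminus M$ is also
$\mathcal H^{2n}$-null. Thus $\m=\mathcal H^{2n}$, which is the
non-collapsing condition of \cite{DPG}.
\end{proof}

In this situation closed bounded subsets of $\hat X$ are compact, and the
local doubling, Poincar\'e and Sobolev inequalities hold \cite{Raj,Sturm}.

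\begin{lemma}\label{lem:local}
Let $O\subset\hat X$ be open and $B(p,r)\Subset O$, with $r\leq1$. Let $v$ be
smooth on $O\cap M$, and either locally bounded on $O$ or in
$W^{1,2}_{loc}(O)$.
\begin{enumerate}
\item If $v\geq0$ and $\Delta v\geq-\Lambda v$ on $O\cap M$, then
$\sup_{B(p,r/2)}v\leq C\fint_{B(p,r)}v\,d\m$, with $C=C(n,\lambda,\Lambda)$.
\item If $v$ and $\Delta v$ are locally bounded on $O$, then $v$ is locally
Lipschitz on $O$, and $\sup_{B(p,r/2)}|\nabla v|\leq
C(n,\lambda)\sup_{B(p,r)}(r^{-1}|v|+r|\Delta v|)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We remove the singular set as in \cite[Section 2]{Sz}. Let $h$ be Lipschitz
with compact support in $O$. If $v$ is locally bounded, then testing with
$\zeta_i^2h^2v$ and using \eqref{eq:cutoff} gives $v\in W^{1,2}_{loc}(O)$.
Testing with $\zeta_ih$ then shows that the inequality, or equation, for
$\Delta v$ holds weakly on $O$. Now (1) is the mean value inequality given by
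Moser iteration \cite{Sturm}, and (2) is Jiang's gradient estimate for the
Poisson equation \cite{Jiang}.
\end{proof}

\subsection{The volume form on a resolution}\label{sec:resolution}
From now on $\omega$ is $\lambda$-admissible. Fix a resolution $\pi:Y\to X$
by blowups, which is an isomorphism over $M$, such that $\pi^{-1}(Z)$ and the
exceptional set $E$ are simple normal crossing divisors. We omit $\pi^*$ from
the notation. Let $s_Z,s_E$ be defining sections of these divisors, and
choose smooth metrics for which their norms are at most $1$. Set
$\ell=\log|s_Z|^2$, and fix a K\"ahler metric $\eta$ on $Y$ with
$\ddbar\ell\geq-\eta/2$. Let $A=1+|\lambda|$, and define $G\in C^\infty(M)$
by
\[ \omega^n=e^{A\varphi+G}\eta^n. \]

On $Y$ the form $\theta$ is semipositive and big, and by (a) the function
$\varphi$ has full non-pluripolar Monge-Amp\`ere mass. By
Darvas-Di~Nezza-Lu~\cite{DDL}, such a function has zero Lelong numbers, and
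it also has full mass with respect to $\theta+s\eta$ for all $s>0$. Using
Skoda's integrability theorem, and expanding in $s$, we obtain
\begin{equation}\label{eq:DDL}
e^{-\varphi}\in L^q(Y)\ \text{ for all }q<\infty,\qquad
\int_M\eta\wedge\omega^{n-1}=\int_Y\eta\wedge\theta^{n-1}.
\end{equation}

\begin{lemma}\label{lem:G}
There is an integer $a>0$ with the following property. Let
$\psi^+=a\log|s_E|^2$, and let $\Theta$ be the smooth form on $Y$ that equals
$-\ddbar\psi^+$ away from $E$. Then $\psi^-=\psi^+-G$ extends to an
$\alpha$-psh function on $Y$, where $\alpha=\Ric(\eta)+A\theta+\Theta$.
\end{lemma}

\begin{proof}
The set $Y\setminus E$ is an open subset of $X^{reg}$, and there
$\alpha+\ddbar\psi^-=\Ric(\omega)+A\omega\geq0$ by (b). So it is enough to
bound $\psi^-$ from above.

Let $U\subset X$ be a small open set, embedded with coordinates $z_i$, on
which $\omega=\ddbar\phi$. For each multi-index $I$ of length $n$, the
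function $\log|dz_I|^2_\omega+A\phi$ is psh on $U^{reg}$. Since $U$ is
normal, it is locally bounded above on $U$ by \cite{GR}. Summing over $I$
gives $\theta^n\leq Ce^G\eta^n$. The Jacobian minors of $\pi$ have no common
zeros outside $E$, so $\theta^n\geq c|s_E|^{2a}\eta^n$ for some $a$. Hence
$\psi^-\leq C$.
\end{proof}

The next lemma is known for log canonical pairs, see \cite{DGG}.

\begin{lemma}\label{lem:N}
The set $N$ is analytic, and $x\notin N$ if and only if $e^G$ is integrable
near $\pi^{-1}(x)$. In this case $e^G\in L^p$ near $\pi^{-1}(x)$ for some
$p>1$. There is a function $\chi\leq0$, smooth on $X\setminus N$ and tending
to $-\infty$ along $N$, such that $\ddbar\chi\geq-C\theta$, and
$\varphi\geq\epsilon\chi-C_\epsilon$ for all small $\epsilon>0$.
\end{lemma}

\begin{proof}
The germs $f$ on $Y$ for which $|f|^2e^G$ is integrable form the coherent
ideal $(\mathcal I(\psi^-):s_E^a)$, where $\mathcal I$ is the multiplier
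ideal. Its direct image is a coherent ideal $\mathcal J\subset\mathcal O_X$.
Let $N'$ be its zero set. Using local generators $f_{\nu,i}$ of $\mathcal J$
and smooth cutoff functions $h_\nu$, define
$\chi=\log\sum h_\nu^2|f_{\nu,i}|^2-C\leq0$. Then $\ddbar\chi\geq-C\theta$,
as in \cite[Lemma 2.1]{DP}.

By the strong openness theorem \cite{GZ}, $e^{\chi+G}\in L^p(Y)$ for some
$p>1$. Since $e^{A\varphi+G}\in L^1$, it follows from \eqref{eq:DDL} that
$e^G\in L^{p_1}$ for every $p_1<1$. So for small $\epsilon>0$, H\"older's
inequality shows that
\[ e^{A\epsilon\chi+G}=(e^{\chi+G})^{A\epsilon}(e^G)^{1-A\epsilon}\in L^{p_2}
\quad\text{for some }p_2>1. \]
By \cite{EGZ} there is a bounded $\theta/2$-psh function $w$, and $c>0$, with
$(\theta/2+\ddbar w)^n=c\,e^{A\epsilon\chi+G}\eta^n$. We normalize it so that
$e^{Aw}\leq c$. For small $\epsilon$, the function $u=w+\epsilon\chi$ is
$\theta$-psh, and $(\theta+\ddbar u)^n\geq e^{Au+G}\eta^n$ on $M$. As
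$\varphi$ has full mass, the comparison principle
\cite[Corollary 2.3]{BEGZ} gives
\[ \int_{\{\varphi<u\}}e^{Au+G}\eta^n\leq
\int_{\{\varphi<u\}}e^{A\varphi+G}\eta^n<\infty. \]
Therefore $\varphi\geq u$, and in particular $N\subset N'$. Conversely, if
$\varphi$ is bounded near $x$, then $e^G\leq Ce^{A\varphi+G}$ is integrable
near $\pi^{-1}(x)$. So $N=N'$.
\end{proof}

\section{The RCD property}\label{sec:RCD}

\subsection{A truncated Bochner identity}

\begin{lemma}\label{lem:bochner}
Let $u$ be a smooth real function on a compact K\"ahler manifold with
$\Ric\geq\lambda-\rho$, where $\rho\geq0$. For every $\delta>0$ we have
\[ \int\frac{|u_{ik}|^2}{(1+\delta|\partial u|^2)^2}\leq
\int\Big(\frac14(\Delta u)^2+|\lambda||\partial u|^2+\frac\rho\delta\Big),
\qquad \int|u_{i\bar k}|^2=\frac14\int(\Delta u)^2. \]
\end{lemma}

\begin{proof}
We use covariant derivatives in a unitary frame and sum over all indices. The
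second identity follows by integrating by parts twice. For the first, set
\[ q=u_iu_{\bar i},\qquad w=1+\delta q,\qquad a_k=u_{ik}u_{\bar i},\qquad
b_{\bar k}=u_{i\bar k}u_{\bar i}. \]
Then $q_k=a_k+\overline{b_{\bar k}}$, so the mixed terms cancel in
$a_kq_{\bar k}-b_{\bar k}q_k=|a|^2-|b|^2$. Together with
$u_{ik\bar k}-u_{i\bar kk}=R_{i\bar l}u_l$, this gives
\[ \nabla_{\bar k}\Big(\frac{a_k}w\Big)-\nabla_k\Big(\frac{b_{\bar k}}w\Big)
=\frac{|u_{ik}|^2-|u_{i\bar k}|^2+R_{i\bar l}u_lu_{\bar i}}{w}
-\delta\,\frac{|a|^2-|b|^2}{w^2}. \]
The left side has integral zero. Since $|a|^2\leq q|u_{ik}|^2$ and
$q/w\leq\min(q,\delta^{-1})$, the right side is at least
$w^{-2}|u_{ik}|^2-|u_{i\bar k}|^2-|\lambda|q-\rho/\delta$.
\end{proof}

\subsection{Proof of the RCD property}
Let $\omega_j$ be given by Theorem~\ref{thm:approx}, with $Y$ and $\eta$ as
in Section~\ref{sec:resolution}. We write $\Delta_j$ and $\m_j$ for the
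Laplacian and the volume measure of $\omega_j$.

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
We first construct cutoff functions. Fix a smooth convex function $\kappa$
with $\kappa(s)=0$ for $s\leq-1$ and $\kappa(s)=s$ for $s\geq1$. The function
$\ell_i=\kappa(\ell+i)-i$ is smooth on $Y$, takes values in $[-i,0]$, and
satisfies $\eta+\ddbar\ell_i\geq0$. Therefore
\[ \int_Y\sqrt{-1}\partial\ell_i\wedge\bar\partial\ell_i\wedge\omega_j^{n-1}
\leq\int_Y(-\ell_i)(\eta+\ddbar\ell_i)\wedge\omega_j^{n-1}
\leq i\int_Y\eta\wedge\omega_j^{n-1}\leq Ci. \]
Letting $j\to\infty$, we see that $\zeta_i=1+\ell_i/i$ satisfies
\eqref{eq:cutoff}.

Next let $f\in C_c^\infty(M)$, and solve $u_j-\Delta_ju_j=f$ on $Y$. The
$L^2(\m_j)$ norms of $u_j$, $\nabla u_j$ and $\Delta_ju_j$ are at most
$\|f\|_{L^2(\m_j)}$. By interior estimates, a subsequence converges in
$C^\infty_{loc}(M)$ to a function $u\in W^{1,2}(M)$ with $u-\Delta u=f$. Thus
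$u=(1-\Delta)^{-1}f$.

Apply Lemma~\ref{lem:bochner} to $u_j$, and let $j\to\infty$ with $\delta$
fixed. The term $\delta^{-1}\int\rho_j\,d\m_j$ tends to zero. Then let
$\delta\to0$. By Fatou's lemma,
\[ \|\nabla^2u\|_{L^2(M)}\leq C(n,\lambda)\|f\|_{L^2(M)}. \]
Since $C_c^\infty(M)$ is dense in $L^2$, it follows that $\nabla^2u\in L^2$
for all $u\in D(\Delta)$. We conclude by Proposition~\ref{prop:criterion}.
\end{proof}

\section{Homeomorphism with the underlying space}\label{sec:homeo}

\subsection{The map from $\hat X$ to $X$}
We begin with a Schwarz lemma. Compare \cite{Sz,CCHSTT} for bounded
potentials, and \cite[Propositions 3.4 and 4.1]{FS} for projective pairs.

\begin{prop}\label{prop:schwarz}
Let $H=\tr_\omega\theta$. Then $H$ is locally bounded on $X\setminus N$, and
both $H$ and $\varphi$ are locally bounded on $\hat X$.
\end{prop}

\begin{proof}
Let $H_j=\tr_{\omega_j}\theta$. The bisectional curvature of $\theta$ on
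$X^{reg}$ is bounded above, so the Chern-Lu inequality gives
$\Delta_j\log H_j\geq-C(1+\rho_j+H_j)$ on $M$. By convexity the same bound
holds for $\log(1+H_j)$, which is smooth on $Y$. We also have
$-\Delta_j\varphi_j\geq2H_j-2n$. So for a large constant $B$, the function
$v_j=1+\log(1+H_j)-B\varphi_j$ satisfies
\begin{equation}\label{eq:vj}
\Delta_jv_j\geq2H_j-C_0-C_0\rho_j\quad\text{on }Y.
\end{equation}
On $M$ the $v_j$ converge to $v=1+\log(1+H)-B\varphi\geq1$, and
$\Delta v\geq-C_0$. Since $\m_j(Y)\to\m(M)$, we can pass to the limit in
integrals of uniformly bounded functions that converge locally uniformly on
$M$. Let $T_a(s)=\min\{(s-a)_+,1\}$.

For the first claim, use Lemma~\ref{lem:N} to choose a small positive
multiple $\chi_1$ of $\chi$ with $\ddbar\chi_1\geq-\theta/2$ and
$B\varphi\geq\chi_1-C$. Then $v+\chi_1\leq\log(1+H)+C$, so we can fix $a$
such that $H>C_0$ wherever $v+\chi_1>a$. The function $T_a(v_j+\chi_1)$ is
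Lipschitz on $Y$ and vanishes near $\pi^{-1}(N)$. Hence
\begin{align*}
0&\geq\int_YT_a(v_j+\chi_1)\,\Delta_j(v_j+\chi_1)\,d\m_j\\
&\geq\int_YT_a(v_j+\chi_1)(H_j-C_0)\,d\m_j-C_0\int_Y\rho_j\,d\m_j.
\end{align*}
By Fatou's lemma $\int_MT_a(v+\chi_1)(H-C_0)\,d\m\leq0$. This forces
$v+\chi_1\leq a$, and so $H\leq e^{a-\chi_1}$.

For the second claim we show that $v$ is locally bounded on $\hat X$.
Multiplying \eqref{eq:vj} by $T_a(v_j)$, integrating, and letting
$j\to\infty$, we get for every $a$
\begin{equation}\label{eq:flux}
\int_M|\nabla T_a(v)|^2\,d\m\leq C_0\,\m(\{v>a\}).
\end{equation}
Summing over the integers $a\geq1$ with weights $a^{-1-\epsilon}$ shows that
$v^{(1-\epsilon)/2}$ has finite energy for each $\epsilon\in(0,1)$. The local
Sobolev-Poincar\'e inequality, applied to its truncations, then gives
$v\in L^{1+\gamma}_{loc}(\hat X)$ for some $\gamma>0$.

Suppose now that $v\in L^{1+\gamma}_{loc}$ for a given $\gamma>0$. Let
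$g(s)=s^\gamma/(1+\delta s^\gamma)$. This function is bounded, and
$g^2/g'=s^{1+\gamma}/\gamma$. Let $h$ be Lipschitz with compact support in
$\hat X$, and test $\Delta v\geq-C_0$ with $\zeta_ih^2g(v)(1-T_a(v))$. We can
let $i\to\infty$, because $v$ has finite energy on $\{v<a+1\}$. We absorb the
term containing $\nabla h$ by the Cauchy-Schwarz inequality. The term
containing $\nabla T_a(v)$ tends to zero as $a\to\infty$, by \eqref{eq:flux}.
The result is
\[ \int h^2g'(v)|\nabla v|^2\,d\m\leq
C_\gamma\int(h^2+|\nabla h|^2)\,v^{1+\gamma}\,d\m. \]
Letting $\delta\to0$ gives $v^{(1+\gamma)/2}\in W^{1,2}_{loc}$, and so
$v\in L^{(1+\gamma)n/(n-1)}_{loc}$. After finitely many steps we can take
$\gamma=1$. Then $v\in W^{1,2}_{loc}(\hat X)$, and Lemma~\ref{lem:local}(1)
applies.
\end{proof}

It follows that the inclusion of $M$ extends to a continuous map
$\Phi:\hat X\to X$, which is locally Lipschitz with respect to local
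embeddings of $X$. Since $\Delta\varphi=2n-2H$, Lemma~\ref{lem:local}(2)
shows that $\varphi|_M$ extends to a locally Lipschitz function
$\hat\varphi$ on $\hat X$. By upper semicontinuity,
\begin{equation}\label{eq:usc}
-\infty<\hat\varphi(p)\leq\varphi(\Phi(p))\quad\text{for all }p\in\hat X.
\end{equation}

\subsection{Decay of the Bergman kernel}\label{sec:bergman}
Fix a point of $X\setminus N$ and a local embedding centered at it. Write
$U_r=X\cap\{|z|<r\}$ and $\hat U_r=\Phi^{-1}(U_r)$. We scale the embedding so
that $\overline U_3$ is a compact subset of $X\setminus N$, near which
$\theta=\ddbar\phi_\theta$. Then $\phi=\phi_\theta+\varphi$ is bounded and
psh on $U_3$. Let $\hat\phi=\phi_\theta\circ\Phi+\hat\varphi$. Since
$\omega\geq c\theta$ on $U_3$, for $r<r'\leq3$ the set $\hat U_r$ is at
positive distance from $\hat X\setminus\hat U_{r'}$.

For large real $k$, let $L^2_k=L^2(U_2\cap M,e^{-k\phi}\m)$, with norm
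$\|\cdot\|_k$. Let $\mathcal A_k$ be the subspace of holomorphic functions,
and $\Pi_k$ the orthogonal projection onto it. Elements of $\mathcal A_k$ are
square integrable for $\theta^n$. So they extend to $U_2^{reg}$, and then to
$U_2$ by normality. The submean inequality on analytic sets gives
\begin{equation}\label{eq:crude}
\sup_{U_{3/2}}|f|\leq e^{Ck}\|f\|_k\quad\text{for }f\in\mathcal A_k.
\end{equation}
The manifold $U_2\cap M$ carries a complete K\"ahler metric, and
$k\omega+\Ric(\omega)\geq k\omega/2$ on it. So H\"ormander's estimate, in the
form given by Demailly~\cite{Dem82}, says that
\begin{equation}\label{eq:hormander}
\|g-\Pi_kg\|_k^2\leq\frac2k\|\bar\partial g\|_k^2
\quad\text{for }g\in\mathcal D:=\{g\in L^2_k:\bar\partial g\in L^2_k\}.
\end{equation}

Off-diagonal decay of Bergman kernels is classical on smooth spaces, see
\cite{Delin}. The argument of Combes-Thomas~\cite{CT} uses nothing but
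\eqref{eq:hormander}, so it applies here.

\begin{lemma}\label{lem:CT}
Let $\epsilon_0=1/40$. If $\tau$ is a bounded real Lipschitz function with
$|\nabla\tau|\leq\epsilon_0\sqrt k$, then $e^\tau\Pi_ke^{-\tau}$ has norm at
most $3$ on $L^2_k$.
\end{lemma}

\begin{proof}
Let $\Box$ be the self-adjoint operator of the closed form
$\|\bar\partial g\|_k^2$ on $\mathcal D$. Its kernel is $\mathcal A_k$, and by
\eqref{eq:hormander} the rest of its spectrum lies in $[k/2,\infty)$. Give
$\mathcal D$ the norm $(\|\bar\partial g\|_k^2+k\|g\|_k^2)^{1/2}$. For
$w\in\mathbb C$ with $|w|=k/4$, the spectral theorem shows that
$\Box-w:\mathcal D\to\mathcal D^*$ has an inverse of norm at most $6$.

Multiplication by $e^{\pm\tau}$ preserves $\mathcal D$, and
$e^\tau\Box e^{-\tau}$ is given by the form
$\langle\bar\partial g_1-g_1\bar\partial\tau,\,
\bar\partial g_2+g_2\bar\partial\tau\rangle_k$. It differs from $\Box$ by an
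operator of norm at most $2\epsilon_0+\epsilon_0^2<1/12$. So
$e^\tau(\Box-w)^{-1}e^{-\tau}$ has norm at most $12$ from $\mathcal D^*$ to
$\mathcal D$, and at most $12/k$ on $L^2_k$. Now integrate over the circle
$|w|=k/4$.
\end{proof}

\begin{lemma}\label{lem:proper}
The map $\Phi:\Phi^{-1}(X\setminus N)\to X\setminus N$ is proper and
surjective.
\end{lemma}

\begin{proof}
It is enough to show that $\hat U_1$ is bounded. The map is then proper, and
its image is closed and contains the dense set $M$.

Fix $o\in M$, and $r_0\in(0,1)$ such that $B(p,r_0)\subset\hat U_{3/2}$ for
all $p\in\hat U_1$. By Bishop-Gromov, $\m(B(p,r_0))\geq ce^{-C_1d(o,p)}$. Fix
a large $k$ with $2\epsilon_0\sqrt k>C_1$. We have $1\in\mathcal A_k$. So if
$g\in C_c^\infty(U_2\cap M)$ is close enough to $1$ in $L^2_k$, then
$|\Pi_kg|\geq1/2$ on $U_{3/2}$ by \eqref{eq:crude}. Apply Lemma~\ref{lem:CT}
with $\tau=\epsilon_0\sqrt k\min\{d(o,\cdot),R\}$, and let $R\to\infty$. This
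gives
\[ \int_{\hat U_{3/2}}e^{2\epsilon_0\sqrt k\,d(o,\cdot)}\,d\m<\infty. \]
Restricting the integral to $B(p,r_0)$, we see that
$e^{(2\epsilon_0\sqrt k-C_1)d(o,p)}$ is bounded for $p\in\hat U_1$.
\end{proof}

In particular $\hat U_3$ is relatively compact. So for $p\in\hat U_2$ we have
$\m(B(p,1/k))\geq ck^{-2n}$, and the oscillation of $k\hat\phi$ on $B(p,1/k)$
is uniformly bounded. For a holomorphic function $f$ set
\[ \mathrm{ev}_p(f)=f(\Phi(p))\,e^{-k\hat\phi(p)/2}. \]
Let $\sigma\in(0,1]$. Applying Lemma~\ref{lem:local}(1) to the subharmonic
functions $(|f|^2+\epsilon)^\sigma$, and letting $\epsilon\to0$, we get
\begin{equation}\label{eq:mean}
|\mathrm{ev}_p(f)|^{2\sigma}\leq Ck^{2n}\int_{B(p,1/k)}
\big(|f|^2e^{-k\phi}\big)^\sigma d\m.
\end{equation}
This holds for large $k$ if $f\in\mathcal O(U_{r+1})$ and $p\in\hat U_r$,
where $r=1,2$.

For $p\in\hat U_1$, define $K_p\in\mathcal A_k$ by
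$\mathrm{ev}_p(f)=\langle f,K_p\rangle_k$. We suppress its dependence on $k$.

\begin{prop}\label{prop:offdiag}
For $p,q\in\hat U_1$ and large $k$ we have
\[ |\langle K_p,K_q\rangle_k|\leq Ck^{2n}e^{-\epsilon_0\sqrt k\,d(p,q)}. \]
\end{prop}

\begin{proof}
By \eqref{eq:mean} with $\sigma=1$ and the Hahn-Banach theorem,
$K_p=\Pi_kg_p$ for some $g_p$ supported in $B(p,1/k)$ with
$\|g_p\|_k\leq Ck^n$. Then
$\langle K_p,K_q\rangle_k=\langle\Pi_kg_p,g_q\rangle_k$, and we apply
Lemma~\ref{lem:CT} with $\tau=\epsilon_0\sqrt k\,d(p,\cdot)$.
\end{proof}

\subsection{Extension from a singular point}
We use the following form of the Ohsawa-Takegoshi-Manivel theorem, see
Demailly~\cite{Dem00}, and Zhou-Zhu~\cite{ZZ} for singular metrics.

\begin{thm}\label{thm:OT}
Let $W$ be a weakly pseudoconvex K\"ahler manifold, and let $S\subset W$ be a
smooth hypersurface. Let $h_S$ be a smooth metric on $\mathcal O(S)$, with
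curvature $\Theta_S$, for which the defining section is bounded. Let
$\delta>0$, and let $(L,h_L)$ be a line bundle with a singular metric whose
curvature satisfies $\Theta_L\geq0$ and $\Theta_L\geq\delta\Theta_S$. Then
every $u\in H^0(S,K_S+L)$ of finite $L^2$ norm has an extension
$\tilde u\in H^0(W,K_W+S+L)$ with
\[ \int_W|\tilde u|^2_{h_Sh_L}\leq C\int_S|u|^2_{h_L}, \]
where $C$ depends only on $h_S$ and $\delta$.
\end{thm}

\begin{prop}\label{prop:diag}
For each $x\in U_1$ there is an integer $b$ such that $\|K_p\|_k\geq k^{-b}$
for all $p\in\Phi^{-1}(x)$ and all $k\geq b$.
\end{prop}

\begin{proof}
The constants in this proof may depend on $x$, but not on $k$.

\emph{Step 1. Replacing the Ricci current by a divisor.}
Since $\theta$ is big on $Y$, there is a quasi-psh function $\psi_0$ with
$\theta+\ddbar\psi_0\geq c\eta$, see \cite{DP}. By Lemma~\ref{lem:N} and
H\"older's inequality, we can fix $\epsilon>0$ such that
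$e^{G-\epsilon\psi_0}$ is integrable near $\pi^{-1}(\overline U_3)$. By
Lemma~\ref{lem:G}, $\alpha+\epsilon\theta+\ddbar(\psi^-+\epsilon\psi_0)$ is a
K\"ahler current. Demailly's regularization theorem~\cite{Dem92} gives a
function $\psi_1\geq\psi^-+\epsilon\psi_0-C$ with analytic singularities,
such that $\alpha+\epsilon\theta+\ddbar\psi_1$ is still a K\"ahler current.
Note that $e^{\psi^+-\psi_1}$ is integrable near $\pi^{-1}(\overline U_3)$.

Let $\mu:Y'\to Y$ be a common log resolution of the singularities of
$\psi_1$, of $E$, and of the maximal ideal of $x$. The latter pulls back to
$\mathcal O(-F)$ for an effective divisor $F$. Let $D'$ be the divisor of
poles of $\mu^*\psi_1$, plus a small effective $\mu$-exceptional divisor
whose negative is $\mu$-ample. Then
$\mu^*[\alpha+\epsilon\theta]-2\pi c_1(D')$ contains a K\"ahler form $\beta$.
Set $A'=A+\epsilon$ and $\Gamma=D'-a\mu^*E-K_{Y'/Y}$. By the definition of
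$\alpha$,
\begin{equation}\label{eq:beta}
[\beta]=A'[\theta]-2\pi c_1(K_{Y'}+\Gamma).
\end{equation}
The components of $\Gamma$ with negative coefficient are exceptional over
$X$. The integrability of $e^{\psi^+-\psi_1}$ shows that the components
meeting the preimage of $\overline U_3$ have coefficient less than $1$.

\emph{Step 2. Choosing a divisor over $x$.}
We use the tie-breaking trick of Kawamata and Shokurov. Let $t>0$ be the
smallest number such that some component of $F$ has coefficient $1$ in
$\Gamma+tF$. The K\"ahler cone is open. So after slightly increasing one
coefficient of $\Gamma$, and changing $\beta$ accordingly, we can assume that
there is exactly one such component $S$. Rounding up the negative part, we
write
\[ \Gamma+tF=S+\Gamma'-R. \]
Here $R\geq0$ is an integral divisor, exceptional over $X$. The divisor
$\Gamma'\geq0$ has coefficients less than $1$ over $\overline U_3$, and
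neither $R$ nor $\Gamma'$ contains $S$.

Let $L=R-K_{Y'}-S$. By \eqref{eq:beta},
\[ 2\pi c_1(L)=[\beta]-A'[\theta]+2\pi c_1(\Gamma')-2\pi t\,c_1(F). \]
Choose smooth metrics on the line bundles of these divisors, with curvatures
$\Theta_{\Gamma'}$ and $\Theta_F$, and a smooth metric $h_0$ on $L$ with
curvature $\beta-A'\theta+\Theta_{\Gamma'}-t\Theta_F$. On the preimage
$W\subset Y'$ of $U_3$, which is weakly pseudoconvex, define
\[ h_L=h_0\,e^{-A'\phi_\theta}\,|s_{\Gamma'}|^{-2}
\big(|s_F|^2/|z-x|^2\big)^t. \]
The last factor is smooth and positive up to the boundary of $W$, and the
curvature of $h_L$ is at least $\beta$. So the metrics $h_Le^{-k\phi}$
satisfy the hypotheses of Theorem~\ref{thm:OT}, with $\delta$ independent of
$k$.

\emph{Step 3. Extension.}
The divisor $S$ is compact and maps to $x$, so $\phi$ equals the constant
$\phi(x)$ on $S$. By the normal crossing condition, $|s_{\Gamma'}|^{-2}$ is
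integrable on $S$. Thus the section $s_R|_S$ of $K_S+L$ has squared norm
$Ce^{-k\phi(x)}$. Extend it to a section of $K_W+S+L=R$. Since $R$ is
exceptional and $X$ is normal, the extension has the form $fs_R$ with
$f\in\mathcal O(U_3)$. We have $f(x)=1$, and
\[ \int_W|f|^2e^{-k\phi}|s_R|^2\,\beta^n\leq Ce^{-k\phi(x)}. \]

By Lemma~\ref{lem:N}, on $W$ we have $\m=\varrho\,\beta^n$, with
$\varrho\in L^{p_0}$ for some $p_0>1$. For small $\sigma>0$ the function
$(\varrho|s_R|^{-2\sigma})^{1/(1-\sigma)}$ is therefore integrable, and
H\"older's inequality gives
\[ \int_{U_3\cap M}\big(|f|^2e^{-k\phi}\big)^\sigma d\m
\leq Ce^{-\sigma k\phi(x)}. \]
By \eqref{eq:mean}, $|f|^2e^{-k\phi}\leq Ck^{2n/\sigma}e^{-k\phi(x)}$ on
$U_2\cap M$. Hence $\|f\|_k\leq Ck^{n/\sigma}e^{-k\phi(x)/2}$. On the other
hand, if $\Phi(p)=x$, then $|\mathrm{ev}_p(f)|\geq e^{-k\phi(x)/2}$ by
\eqref{eq:usc}. It follows that $\|K_p\|_k\geq ck^{-n/\sigma}$ for large $k$.
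\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
The set $N$ is analytic by Lemma~\ref{lem:N}. Suppose that
$\Phi(p)=\Phi(q)\in U_1$. Then $K_p$ and $K_q$ are proportional, so
Propositions~\ref{prop:offdiag} and \ref{prop:diag} give
\[ k^{-2b}\leq\|K_p\|_k\|K_q\|_k=|\langle K_p,K_q\rangle_k|
\leq Ck^{2n}e^{-\epsilon_0\sqrt k\,d(p,q)} \]
for all large $k$. Hence $p=q$. With Lemma~\ref{lem:proper}, this shows that
$\Phi$ is a proper continuous bijection from the open set
$\Phi^{-1}(X\setminus N)$ to $X\setminus N$, and so it is a homeomorphism. If
$\varphi=-\infty$ on $N$, then $\Phi^{-1}(N)$ is empty by \eqref{eq:usc}.
\end{proof}

\subsection{The dimension of analytic subsets}
We now regard $X\setminus N$ as a subset of $\hat X$.

\begin{proof}[Proof of Theorem~\ref{thm:main}(3)]
Since $\Phi$ is locally Lipschitz, we have
$\dim_{\mathcal H}(V,d)\geq2\dim_{\mathbb C}V$.

For the converse, write $V$ as a countable union of points and of sets
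$\iota(\frac12\mathbb B)$. Here $\mathbb B\subset\mathbb C^m$ is the unit
ball, $1\leq m\leq\dim_{\mathbb C}V$, and $\iota:\mathbb B\to U_1$ is a
holomorphic map into a chart as in Section~\ref{sec:bergman}. By
Proposition~\ref{prop:diag}, $\iota(\frac12\mathbb B)$ is the union, over
large integers $b$, of the sets
\[ V_b=\{p\in\iota(\tfrac12\mathbb B):\ \|K_p\|_k\geq k^{-b}
\text{ for all }k\geq b\}. \]
So it is enough to show that $\dim_{\mathcal H}V_b\leq2m$.

We count Taylor coefficients, as in Siegel's lemma. Let $\Lambda$ be a large
integer, to be fixed below. For an integer $k$ set $r_k=k^{-1/2}(\log k)^2$
and $J=(\Lambda k)^m$. We claim that for large $k$ there are no $J+1$ points
$p_0,\dots,p_J\in V_b$ with mutual distances at least $r_k$.

Suppose that there are, and let $e_i=K_{p_i}/\|K_{p_i}\|_k$. For $i\neq l$
and large $k$, Proposition~\ref{prop:offdiag} gives
\[ |\langle e_i,e_l\rangle_k|\leq Ck^{2n+2b}e^{-\epsilon_0(\log k)^2}
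\leq\frac1{2J}. \]
There are at most $J$ monomials of degree less than $\Lambda k$ in $m$
variables. So there are constants $c_i$, not all zero, such that for
$f=\sum c_ie_i$ the function $f\circ\iota$ vanishes to order $\Lambda k$ at
the origin. We can assume that $|c_0|=\max|c_i|=1$. Then
\[ |\mathrm{ev}_{p_0}(f)|=\|K_{p_0}\|_k\,|\langle f,e_0\rangle_k|
\geq\tfrac12k^{-b}. \]
On the other hand $\|f\|_k\leq J+1$. So \eqref{eq:crude}, the boundedness of
$\phi$, and the Schwarz lemma on $\mathbb B$ give
\[ |\mathrm{ev}_{p_0}(f)|\leq2^{-\Lambda k}e^{C_2k}(J+1), \]
with $C_2$ independent of $\Lambda$ and $k$. If we fix
$\Lambda>C_2/\log2$, this is a contradiction for large $k$.

By the claim, $V_b$ is covered by $(\Lambda k)^m$ balls of radius $r_k$. For
every $s>2m$ we have $k^mr_k^s\to0$, and so $\mathcal H^s(V_b)=0$.
\end{proof}

\section{Smooth approximations}\label{sec:approx}

In this section we prove Theorem~\ref{thm:approx}, using the notation of
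Section~\ref{sec:resolution}. The reason for the $L^1$ estimate is that
exceptional divisors have zero intersection with $\theta^{n-1}$.
Guenancia~\cite{Gue} used this in a similar way to prove the semistability of
tangent sheaves.

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
Let $t=1/j$, and let $\kappa$ be smooth and convex, with $\kappa(s)=0$ for
$s\leq-1$ and $\kappa(s)=s$ for $s\geq1$. Define
\[ \psi_j^+=\log\big(e^{\psi^+}+e^{-j}(t/2)^n\big),\qquad
\psi_j^-=\kappa(\psi^-+At\ell+j)-j, \]
and $G_j=\psi_j^+-\psi_j^-$. Both functions are smooth on $Y$, the second
because $\psi^-+At\ell\to-\infty$ along $\pi^{-1}(Z)$. They converge to
$\psi^\pm$ in $C^\infty_{loc}(M)$. Each is a convex function, with slope in
$[0,1]$, of a $C\eta$-psh function. So $\ddbar\psi_j^\pm\geq-C\eta$ uniformly
in $j$. Since $\psi_j^-\geq\max\{\psi^-+At\ell,-j\}$, we have
\begin{equation}\label{eq:Gj}
e^{G_j}\leq e^{G-At\ell}+(t/2)^n.
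\end{equation}
By the Aubin-Yau theorem, there is a K\"ahler metric
$\omega_j=\theta+t\eta+\ddbar\varphi_j$ with
\[ \omega_j^n=e^{A\varphi_j+G_j}\eta^n. \]

\emph{Convergence.}
The function $\varphi_j-\varphi-t\ell$ tends to $+\infty$ along
$\pi^{-1}(Z)$, so it has a minimum in $M$. At the minimum
$\omega_j\geq\omega+t\eta/2$. Using \eqref{eq:Gj} and $\varphi+t\ell\leq0$,
at this point we get
\[ e^{A\varphi_j+G_j}\geq e^{A\varphi+G}+(t/2)^n
\geq e^{A(\varphi+t\ell)+G_j}. \]
Therefore
\begin{equation}\label{eq:lower}
\varphi_j\geq\varphi+t\ell\quad\text{on }M.
\end{equation}

In particular $\liminf e^{A\varphi_j+G_j}\geq e^{A\varphi+G}$ on $M$. By
Definition~\ref{defn}(a), the integrals of the functions on the left converge
to the integral of the function on the right. So
$e^{A\varphi_j+G_j}\to e^{A\varphi+G}$ in $L^1(Y)$. With \eqref{eq:lower}
this gives $\varphi_j\to\varphi$ in $L^1_{loc}(M)$. As $\varphi$ is
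continuous on $M$, Hartogs' lemma and \eqref{eq:lower} show that the
convergence is locally uniform.

On a small ball in $M$, the implicit function theorem gives solutions
$\tilde\varphi_j$ of the $j$-th equation, with boundary values $\varphi$,
which converge smoothly to $\varphi$. Savin's small perturbation
theorem~\cite{Savin} applies to the uniformly small functions
$\varphi_j-\tilde\varphi_j$, and gives interior $C^{2,\gamma}$ bounds. By the
Schauder estimates, $\varphi_j\to\varphi$ in $C^\infty_{loc}(M)$.

\emph{The Ricci curvature.}
By Definition~\ref{defn}(a) and \eqref{eq:DDL},
\[ \int_Y(\eta+\omega_j)\wedge\omega_j^{n-1}\to
\int_M(\eta+\omega)\wedge\omega^{n-1}. \]
So given $\epsilon>0$, there is a compact set $Q\subset M$ such that for
large $j$
\begin{equation}\label{eq:tail}
\int_{Y\setminus Q}(\eta+\omega_j)\wedge\omega_j^{n-1}<\epsilon.
\end{equation}
On $Q$ we have $\rho_j\to0$ uniformly. Let $\sigma_j=\Theta+\ddbar\psi_j^+$.
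The equation gives
\[ \Ric(\omega_j)=\Ric(\eta)+A(\theta+t\eta-\omega_j)+\ddbar\psi_j^-
-\ddbar\psi_j^+\geq-A\omega_j-(C\eta+\sigma_j), \]
where we take $C$ so large that $C\eta+\sigma_j\geq0$ for all $j$. Hence
\begin{equation}\label{eq:rho}
\rho_j\,\omega_j^n\leq2A\,\omega_j^n+n(C\eta+\sigma_j)\wedge\omega_j^{n-1}.
\end{equation}
The forms $\sigma_j$ tend to zero uniformly on $Q$. Since
$\dim\pi(E)\leq n-2$, we also have
\[ \int_Y\sigma_j\wedge\omega_j^{n-1}=2\pi a\int_E(\theta+t\eta)^{n-1}\to0. \]
Therefore $\int_{Y\setminus Q}\sigma_j\wedge\omega_j^{n-1}\to0$. Now
\eqref{eq:tail} and \eqref{eq:rho} give
$\limsup\int_Y\rho_j\,\omega_j^n\leq C\epsilon$, with $C$ independent of
$\epsilon$.
\end{proof}

\section{The metric singular set}\label{sec:KE}

It remains to compare the metric and the analytic singular sets. The
following is a local version of a result in \cite[Section 4]{Sz}, with an
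additional statement about Lelong numbers. The idea of controlling $Z$ by a
holomorphic function of finite vanishing order is from that paper, and the
construction of charts follows \cite{DS,LSz}.

\begin{prop}\label{prop:regular}
Let $\omega$ be $\lambda$-admissible, and let $x\in X\setminus N$. Suppose
that $\Ric(\omega)\leq C\omega$ on $M$ near $x$, and that
$x\notin\mathcal S$. Then $x\in X^{reg}$, and the current
$\Ric(\omega)-\lambda\omega$ has zero Lelong number at $x$.
\end{prop}

\begin{proof}
We work in a small chart centered at $x$, as in Section~\ref{sec:bergman},
and pass to subsequences freely.

\emph{Step 1. The limit of $Z$.}
Let $s\not\equiv0$ be a holomorphic function near $x$ that vanishes on $Z$,
and let $\mathsf M(r)=\sup_{B(x,r)}|s|$. By Lemma~\ref{lem:N},
$|s|^{-\sigma}$ is $\m$-integrable near $x$ for some $\sigma>0$. Since
$\m(B(x,r))\geq cr^{2n}$, we get $\mathsf M(r)\geq cr^{2n/\sigma}$. Fix
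$b>2n/\sigma$, so that $r^{-b}\mathsf M(r)\to\infty$ as $r\to0$. Maximizing
this function over intervals $[\epsilon,r_0]$, we find $r_i\to0$ with
$\mathsf M(Rr_i)\leq R^b\mathsf M(r_i)$ for $1\leq R\leq r_0/r_i$.

Let $k_i=r_i^{-2}$. The spaces $(\hat X,k_i\omega,x)$ converge to
$\mathbb R^{2n}$. By Lemma~\ref{lem:local}(2), the functions
$s/\mathsf M(r_i)$ converge locally uniformly to a continuous function
$P\not\equiv0$ of polynomial growth. Let $\Sigma=P^{-1}(0)$. Closed balls
disjoint from $\Sigma$ are limits of balls in $M$ whose Ricci curvature tends
to zero. So by Anderson's theorem~\cite{And}, the metrics and complex
structures converge in $C^{1,\gamma}_{loc}$ on
$\mathbb R^{2n}\setminus\Sigma$.

On a component $O$ of this set the limiting complex structure is constant,
and $P$ is holomorphic. Use this structure to identify $\mathbb R^{2n}$ with
$(\mathbb C^n,\ddbar|z|^2)$. By Rad\'o's theorem $1_OP$ is entire. So $O$ is
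dense, and $P$ is a holomorphic polynomial. Multiplying the $k_i$ by factors
that tend to infinity slowly, and renormalizing $s$, we replace $P$ by its
lowest order homogeneous part. Thus we can assume that $\Sigma$ is a cone, or
empty.

\emph{Step 2. Holomorphic sections.}
Let $L_i$ be the trivial bundle with metric $e^{-k_i\phi}$. Its curvature is
$k_i\omega$. Modulo gauge, the Chern connections converge on
$\mathbb C^n\setminus\Sigma$ to that of $e^{-|z|^2}$, twisted by a flat
unitary connection. Multiplying all the $k_i$ by an integer $l$ leaves the
cone $\Sigma$ unchanged, and raises the flat holonomy to the $l$-th power.
The holonomy lies in a compact group, so some sequence of its powers tends to
the identity. By a diagonal argument, we can assume that the twist is
trivial.

The hypersurface $\Sigma$ has zero capacity. So each of the sections
$1,z_1,\dots,z_n$ is a limit, in $L^2(e^{-|z|^2})$, of smooth sections with
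compact support in $\mathbb C^n\setminus\Sigma$, whose $\bar\partial$ tends
to zero in $L^2$. Transplant these sections to $M$ and apply $\Pi_{k_i}$. By
\eqref{eq:hormander} and a diagonal argument, we obtain
$f_{i,0},\dots,f_{i,n}\in\mathcal A_{k_i}$. They have bounded $L^2$ norms for
the rescaled metrics, and as sections of $L_i$ they converge to
$1,z_1,\dots,z_n$ in $L^2_{loc}(\mathbb C^n\setminus\Sigma)$.

Let $f$ be one of these sections, and let $v=|f|^2+|\nabla f|^2$, computed
using $L_i$ and $k_i\omega$. This function is locally bounded on $U_2$,
because $f$ and $\hat\phi$ are locally Lipschitz. The Bochner formula gives
$\Delta v\geq-Cv$ on $M$, with $C$ independent of $i$. By
Lemma~\ref{lem:local}(1), $v$ is bounded independently of $i$ on rescaled
balls of any fixed radius. It follows that, uniformly on such balls,
\[ \phi_i:=k_i\hat\phi-\log|f_{i,0}|^2\to|z|^2,\qquad
F_i:=\Big(\frac{f_{i,1}}{f_{i,0}},\dots,\frac{f_{i,n}}{f_{i,0}}\Big)
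\to\mathrm{id}_{\mathbb C^n}. \]
Away from $\Sigma$ the holomorphic maps $F_i$ converge in $C^1_{loc}$.

\emph{Step 3. Conclusion.}
Let $\mathbb B\subset\mathbb C^n$ be the unit ball, and let $O_i$ be the part
of $F_i^{-1}(\mathbb B)$ in the rescaled ball of radius $10$ about $x$. For
large $i$ we have $x\in O_i$, and $F_i:O_i\to\mathbb B$ is proper. Its fibers
are compact analytic subsets of $U_2$, so they are finite. Its degree is one,
by the $C^1$ convergence over a small ball disjoint from $\Sigma$. A finite
map of degree one onto a normal space is an isomorphism, so $x\in X^{reg}$.

In the coordinates $F_i$, the function
$u_i=-\log\det((\phi_i)_{p\bar q})-\lambda k_i^{-1}\phi_i$ is a psh potential
for $\Ric(\omega)-\lambda\omega$ on $\mathbb B$. It tends to zero locally
uniformly away from $\Sigma$. The maximum principle, on discs whose
boundaries avoid $\Sigma$, bounds the $u_i$ locally from above. So $u_i\to0$
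in $L^1_{loc}(\mathbb B)$. The Lelong number of $u_i$ at $F_i(x)$ is
independent of $i$, and $F_i(x)\to0$. By upper semicontinuity of Lelong
numbers, it is zero.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bounded}]
The current $\omega$ is $\lambda$-admissible, with $Z=X^{sing}$ and
$N=\emptyset$. Clearly $\mathcal S\subset X^{sing}$, and
$\dim_{\mathbb C}X^{sing}\leq n-2$ by normality. So the first assertions
follow from Theorem~\ref{thm:main}. If the Ricci curvature is also bounded
above, then $\mathcal S=X^{sing}$ by Proposition~\ref{prop:regular}, and
Theorem~\ref{thm:main}(3) gives its dimension.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lc}]
On $X^{reg}$ we have $\Ric(\omega)-\lambda\omega=\xi+2\pi[D]$, so $\omega$ is
$\lambda$-admissible. Moreover $e^G\eta^n=e^{-(A+\lambda)\varphi}\Omega$.
Over $X^{klt}$ the density of $\Omega$ is locally in $L^p$ for some $p>1$, so
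$e^G$ is locally integrable there by \eqref{eq:DDL}. Near every other point
of $X$ the measure $e^G\eta^n\geq\Omega$ has infinite mass. By
Lemma~\ref{lem:N}, $N=X\setminus X^{klt}$.

Next we check that $\varphi=-\infty$ on $N$, as in \cite[Lemma 2.4]{FS}. If
$N\neq\emptyset$, then $\lambda<0$, since the volume is finite. The set $N$
is the image of the divisors in $Y$ with discrepancy $-1$. Let $\{w=0\}$ be
such a divisor, near a general point of it. Then
$e^{|\lambda|\varphi}|w|^{-2}$ is integrable on almost every transversal
disc. By the submean inequality on circles, $\varphi=-\infty$ at the center
of such a disc. So $\varphi=-\infty$ on the whole divisor, and hence on $N$.

Theorem~\ref{thm:main} now shows that $\hat X$ is a non-collapsed
$RCD(\lambda,2n)$ space homeomorphic to $X^{klt}$. By
Proposition~\ref{prop:schwarz}, locally on $X^{klt}$ we have
$\xi\leq C\theta\leq C'\omega$. The current $[D]$ has positive Lelong number
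at each point of $X^{reg}\cap\mathrm{Supp}\,D$. So
Proposition~\ref{prop:regular} gives $\mathcal S=Z\cap X^{klt}$, and
Theorem~\ref{thm:main}(3) gives its dimension.
\end{proof}

\end{document}
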